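\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Lat}{\mathrm{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title{The McMullen Map In Period Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of McMullen, the multipliers of all cycles determine a complex rational map up to finitely many conjugacy classes, unless it is a flexible Latt\`es map. Levy gave a generic version in characteristic larger than the degree. We show that in large degree the cycles of period one and two suffice. There is an absolute constant $C$ such that, in degree $d\ge C$ and characteristic zero or at least $Cd$, the fixed-point multipliers of the second iterate determine every map that is not flexible Latt\`es up to finitely many conjugacy classes. The period and the exceptional set are optimal, and the statement fails in degree $3$. In every degree, and in characteristic zero or larger than the degree, we obtain the same conclusion from the $32$nd iterate. The proofs are algebraic.
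\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge0$, let $f\in k(x)$ have degree $d\ge2$, and write $f^n$ for its $n$th iterate. The derivative of $f^n$ at one of its fixed points does not depend on the coordinate, and is called the \textbf{multiplier} there. Counted with multiplicity, $f^n$ has $d^n+1$ fixed points. The elementary symmetric functions of their multipliers define a morphism
$$\Lambda_n:\M_d\to\mathbb{A}^{d^n+1}$$
on the moduli space of maps of degree $d$~\cite{Sil}. Since $\dim\M_d=2d-2$, the fibers of $\Lambda_1$ have positive dimension once $d\ge4$. So the first of these morphisms that could be finite-to-one is $\Lambda_2$, which records the cycles of period one and two. One well-known family is contracted by every $\Lambda_n$.

\begin{defn}
A map is \textbf{flexible Latt\`es} if it is conjugate to the map induced on $E/\pm1$ by $P\mapsto mP+T$, where $E$ is an elliptic curve, $m\ge2$ is an integer, and $T\in E[2]$. We write $\Lat_d\subset\M_d$ for the set of their classes. It is constructible of dimension at most $1$, and empty unless $d$ is a square.
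\end{defn}

Our main result is that in large degree $\Lambda_2$ contracts nothing else.

\begin{thm}\label{two}
There is an absolute constant $C$ with the following property. If $d\ge C$, and $p=0$ or $p\ge Cd$, then $\Lambda_2$ is finite-to-one on $\M_d(k)\setminus\Lat_d$.
\end{thm}

The remaining degrees and characteristics are covered, with a larger period, by a much shorter argument.

\begin{thm}\label{all}
Let $d\ge2$, and let $p=0$ or $p>d$. Then $\Lambda_{32}$ is finite-to-one on $\M_d(k)\setminus\Lat_d$. If $d\ge74$, so is $\Lambda_8$.
\end{thm}

These theorems sharpen the following two results.

\begin{thm}[McMullen~\cite{McM}]\label{mcm}
For each $d$ there is an $n$ such that $\Lambda_1\times\dots\times\Lambda_n$ is finite-to-one on $\M_d(\mathbb{C})\setminus\Lat_d$.
\end{thm}

\begin{thm}[Levy~\cite{Lev}]\label{levy}
If $p=0$ or $p>d$, there is an $n$ such that $\Lambda_1\times\dots\times\Lambda_n$ is finite-to-one on a dense open subset of $\M_d(k)$.
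\end{thm}

Levy's proof identifies neither the period nor the open set, and he conjectured that the Latt\`es family is the only exception. Over $\mathbb{C}$, Gauthier, Okuyama and Vigny~\cite{GOV} expressed an admissible $n$ in Theorem~\ref{mcm} through quantities from bifurcation theory. Ji and Xie gave a new proof of that theorem~\cite{JX1}, and showed that the full spectrum is generically injective~\cite{JX2}.

Three earlier results concern small periods and are closest to Theorem~\ref{two}. Zhang~\cite{Zha} proved that $\Lambda_1\times\Lambda_2$ is birational onto its image for all $d$ when $p\ne2$; this describes the general fiber, whereas we control every fiber. Huguin~\cite{Hug} proved that it is finite and birational on the moduli space of complex polynomials. Favre~\cite{Fav} proved that the multipliers of period at most $3$ define a proper map on $\M_3(\mathbb{C})$. The finiteness statements of Huguin and Favre come from the blow-up of multipliers under degeneration, which fails for rational maps of degree at least $4$.

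Some lower bound on the degree is needed in Theorem~\ref{two}. This can be seen from the maps without $2$-cycles, which were studied by Baker~\cite{Bak} and Kisaka~\cite{Kis}.

\begin{ex}
For $p\ne2$ and $t\ne0,1$, the cubic map
$$f_t(x)=x-\frac{2x(x-1)(x-t)}{x^2-2tx+t}$$
has fixed points $0,1,\infty,t$, with multipliers $-1,-1,-1,3$. Each of the first three has multiplicity at least $3$ as a fixed point of $f_t^2$, so all ten fixed points of $f_t^2$ are accounted for. Thus $\Lambda_1\times\Lambda_2$ is constant on this family, although the cross-ratio of the fixed points varies.
\end{ex}

We will work with generic points of curves in $\M_d$. Let $K$ be a separable closure of $k(t)$. On $K(x)$, a prime denotes $\partial/\partial x$ and a dot denotes $\partial/\partial t$.

\begin{defn}
A map $f\in K(x)$ is \textbf{$n$-isospectral} if the fixed-point multipliers of $f^n$ lie in $k$. It is \textbf{moving} if there is no $w\in K(x)$ with
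\begin{equation}\label{trivial}
\dot f=w\circ f-f'w.
\end{equation}
It \textbf{preserves a connection} if there is an $\eta\in K(x)$ with
\begin{equation}\label{conn}
f''/f'=\eta-f'\cdot(\eta\circ f).
\end{equation}
\end{defn}

These properties are invariant under conjugation by $\PGL_2(k)$. Here $w$ transforms as a vector field, and $\eta$ as $q''/q'$ does for a function $q$. We will prove the following.

\begin{thm}\label{main}
There is an absolute constant $C$ such that a moving map $f\in K(x)$ of degree $d$ preserves a connection in each of the following cases:
\begin{enumerate}
\item[(a)] $f$ is $2$-isospectral, $d\ge C$, and $p=0$ or $p\ge Cd$;
\item[(b)] $f$ is $8j$-isospectral for some $j\le4$ with $d^j\ge74$, and $p=0$ or $p>d$.
\end{enumerate}
\end{thm}

The two theorems above follow from this and two facts proved in Section~\ref{families}.

\begin{proof}[Proof of Theorems~\ref{two} and~\ref{all}]
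Every $\Lambda_n$ determines $\Lambda_1$ up to finitely many choices, and $\Lambda_1$ is injective on $\M_2$ in all characteristics~\cite{Sil}. So let $d\ge3$, and note that $d^4\ge74$. Suppose that a fiber of the morphism $\Lambda_n$ in question has infinitely many points outside $\Lat_d$. It then contains an irreducible curve whose generic point is not flexible Latt\`es. By Lemma~\ref{normal}, this point is represented by a moving map $f$. The map $f$ is $n$-isospectral, hence $1$-isospectral, and it preserves a connection by Theorem~\ref{main}. It is not conjugate to a map defined over $k$. This contradicts Proposition~\ref{lattes}.
\end{proof}

Our proof of Theorem~\ref{two} is by compactness and gives no value for $C$. We do not determine the least period when $4\le d<C$ or when $d<p<Cd$; in those ranges we have only Theorem~\ref{all}.

In Section~\ref{families} we turn isospectrality into a polynomial identity in independent variables, by means of an auxiliary polynomial in the style of Stepanov~\cite{Ste}. In period two, the identity says that two families of lines in $\PP^3$ meet each other. Section~\ref{proof} proves Theorem~\ref{main}(a) by going through the ways in which this can happen, and Section~\ref{arbitrary} proves part (b). Two other ingredients have classical models. Lemma~\ref{places} is an algebraic form of the Fuchs--Malmquist conditions for first-order differential equations. Proposition~\ref{lattes} adapts the usual count for parabolic orbifolds~\cite{Mil}; for invariant connections in characteristic zero, see Casale~\cite{Cas}.

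\section{Isospectral Families}\label{families}

In this section $p=0$ or $p>d$, so every local degree $e_z$ of a map of degree $d$ is invertible in $k$. We use two simple remarks. First, a nonempty finite set $S$ with $f^{-1}S\subseteq S$ contains a critical value, since otherwise it would have $d|S|$ preimages. Second, suppose that $f\in\overline K(x)$ is not in $k(x)$. The ratios of its coefficients generate a function field in one variable over $k$. If we replace $t$ by a separating element of that field, then $f\in K(x)$ and $\dot f\ne0$.

\begin{lem}\label{normal}
The generic point of an irreducible curve in $\M_d$ is represented by a moving map.
\end{lem}

\begin{proof}
Take a representative $f$. If it has at least three critical points, move three of them into $\PP^1(k)$. Otherwise it has exactly two. Since $f$ is not conjugate to $x^{\pm d}$, it then has a critical value that is not critical, and we move this value and the two critical points into $\PP^1(k)$. Now choose $t$ so that $\dot f\ne0$, and suppose that \eqref{trivial} holds.

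If the vector field $w$ has a pole of order $m$ at $f(z)$, it has a pole of order $e_zm+e_z-1$ at $z$. The first remark, applied to the poles of maximal order, shows that $w$ has no poles. At a critical point $z\in\PP^1(k)$, the terms of order $e_z-1$ and of order $0$ in \eqref{trivial} give $w(z)=0$ and $w(f(z))=\partial_t(f(z))$. So $w$ vanishes at our three points. Hence $w=0$ and $\dot f=0$, a contradiction.
\end{proof}

\begin{prop}\label{lattes}
If $f$ is $1$-isospectral and preserves a connection, then over $\overline K$ it is either flexible Latt\`es or conjugate to a map defined over $k$.
\end{prop}

\begin{proof}
A pole of the connection of order $m\ge2$ at $f(z)$ gives one of order $e_z(m-1)+1$ at $z$. By the first remark, all poles are simple. Let $\Sigma\subset\PP^1$ be the set of poles, let $s=|\Sigma|$, and let $\theta_z$ be $1$ plus the residue at $z$. Equation \eqref{conn} and the residue theorem give
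$$\theta_z=e_z\theta_{f(z)},\qquad\sum_z(1-\theta_z)=2.$$
In particular $s\ge1$. The critical points outside $f^{-1}\Sigma$ are exactly the points of $\Sigma_0=\Sigma\setminus f^{-1}\Sigma$. For $y\in\Sigma$, all points of $f^{-1}(y)\setminus\Sigma$ have the same local degree $\nu_y\ge2$, and $\theta_y=1/\nu_y$; if there are no such points, put $\nu_y=\infty$. By the Riemann--Hurwitz formula,
\begin{equation}\label{RH}
(s-2)d+2+\sum_{z\in\Sigma_0}(e_z-1)=|f^{-1}\Sigma|\le s-|\Sigma_0|+d\sum_{y\in\Sigma}\frac1{\nu_y}.
\end{equation}

\emph{Suppose $s\ge4$.} We have $sd\ge2|f^{-1}\Sigma|-s\ge2(s-2)d+4-s$. This forces $s=4$ and equality throughout. So $\Sigma\subseteq f^{-1}\Sigma$, and the local degree is $1$ on $\Sigma$ and $2$ on the rest of $f^{-1}\Sigma$. Therefore $f$ lifts to the elliptic curve $E$ that is the double cover branched over $\Sigma$. The lift is an isogeny followed by translation by a $2$-torsion point. If $j(E)\in k$, all these data descend to $k$. Otherwise $\operatorname{End}E=\mathbb{Z}$, and $f$ is flexible Latt\`es.

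\emph{Suppose $s=3$}, say $\Sigma=\{0,1,\infty\}$. If $\Sigma_0\ne\emptyset$, then \eqref{RH} gives $\sum1/\nu_y>1$. The $\nu_y$ are then $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. In each case $\sum1/\nu_y-1$ is the reciprocal of an integer, which contradicts $\sum_{y\in\Sigma}\theta_y=1$. So $\Sigma_0=\emptyset$. If $f\notin k(x)$, choose $t$ with $\dot f\ne0$. The vector field $\dot f/f'$ is regular outside $f^{-1}\Sigma$. Each $z\in f^{-1}\Sigma$ has degree at most $d$ over $K$, hence is $K$-rational, and the vector field is regular there with value $-\dot z$. So it is regular on $\PP^1$ and vanishes at three points, contradicting $\dot f\neq0$.

\emph{Suppose $s=2$}, say $\Sigma=\{0,\infty\}$, so that $\theta_0+\theta_\infty=0$. If $\Sigma_0=\emptyset$, then $f^{-1}\Sigma=\Sigma$ by \eqref{RH}, and $f$ is conjugate to $x^{\pm d}$. If $\Sigma_0=\Sigma$, then $e_0+e_\infty$ vanishes in $k$ and is at most $d$ by \eqref{RH}, which is impossible. So we may take $\Sigma_0=\{0\}$, and $\eta=(e-1)/x$ with $e=e_0$. Then $q=f/f'$ is a Laurent polynomial with exponents in $[1-e,1]$ and a pole at $0$, and $q'+\eta q=e$ by \eqref{conn}. After rescaling $x$, this gives $q=x+x^{1-e}$. So the zeros and poles of $f$ lie in $\PP^1(k)$, and $f=\gamma f_0$ with $f_0\in k(x)$ and $\gamma\in\overline K$. A finite fixed point $z$ is nonzero and has multiplier $z^e/(z^e+1)$, so $z\in k$ and $\gamma\in k$. If $\infty$ is the only fixed point, its multiplier is $1$, and again $\gamma\in k$.

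\emph{Suppose $s=1$}, say $\Sigma=\{\infty\}$. Then $\eta=0$ and $f''=0$. So $f$ is not a polynomial, and the order $m$ of a finite pole satisfies $m(m+1)=0$ in $k$. Hence $m=d=p-1$, and $f$ is conjugate to $x^{1-p}+\gamma$. A fixed point $z$ of this map has multiplier $z^{-p}$, so $z\in k$ and $\gamma\in k$.
\end{proof}

We now express isospectrality as an identity. To a separable map $g=P/Q\in K(x)$ of degree $D$, attach the vector
$$\phi_g=(u,\ell,h,b,a,c)=\Bigl(1,\ g',\ \dot g,\ \frac{g''}{g'},\ \frac{\dot g'}{g'},\ \dot g'-\frac{\dot g g''}{g'}\Bigr).$$
With $R=P'Q-PQ'$ and $U=\dot PQ-P\dot Q$, the vector
$$\Phi=RQ^2\phi_g=\bigl(RQ^2,\ R^2,\ RU,\ Q^2R'-2QQ'R,\ Q^2\dot R-2Q\dot QR,\ U'R-UR'\bigr)$$
consists of polynomials of degree at most $4D-2$. For $n\ge2$ vectors $(u_i,\ell_i,h_i,b_i,a_i,c_i)$ indexed by $\mathbb{Z}/n$, define the multilinear form
$$J_n=\sum_ia_i\prod_{m\ne i}u_m-\sum_ic_i\prod_{m\ne i}\ell_m+\sum_{i\ne j}h_jb_i\prod_{m\in(j,i)}\ell_m\prod_{m\in(i,j)}u_m,$$
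where $(j,i)$ is the cyclic interval $\{j+1,\dots,i-1\}$.

\begin{prop}\label{identity}
Let $D\ge74$ and $n\ge2$. Suppose that $g$ is $n$-isospectral and that $g^n(\infty)\ne\infty$. Then there is a vector $\Psi\in K[x,y]^6$, of degree at most $6$ in $y$, such that $\Psi(x,g(x))$ is a nonzero $K(x)$-multiple of $\phi_g$ and
\begin{equation}\label{id}
J_n\bigl(\Psi(x_1,x_2),\Psi(x_2,x_3),\dots,\Psi(x_n,x_1)\bigr)=0\quad\text{in }K[x_1,\dots,x_n].
\end{equation}
\end{prop}

The condition at $\infty$ can be arranged by a conjugation over $k$, and we assume it whenever we apply the proposition.

\begin{proof}
Consider the linear system $Q^6\Psi(x,g(x))=A(x)\Phi(x)$, where $\deg_x\Psi\le D-7$, $\deg_y\Psi\le6$ and $\deg A\le3D-5$. It has $45D-256$ unknowns and $42D-36$ equations, so it has a nonzero solution. No nonzero polynomial of degree less than $D$ in $x$ vanishes on the graph of $g$, so $A\ne0$.

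Put $F=g^n$, $G=F-x$ and
$$I=(1-F')\dot F'+F''\dot F=G''\dot G-G'\dot G'.$$
We claim that $G$ divides $I$ locally at each fixed point $z$ of $F$. If $z$ is simple, differentiate the relations $G(z)=0$ and $G'(z)\in k$ in $t$, and eliminate $\dot z$. If $z\in K$ has multiplicity $m\ge2$, replace $\partial_t$ by $\partial_t+\dot z\partial_x$. This derivation kills $x-z$ and gives the same $I$, so $I$ vanishes to order at least $2m-2\ge m$. If $z\notin K$, its minimal polynomial has zero derivative, so $G$ divides both $G'$ and $G''$ locally. This proves the claim.

Now set $x_i=g^{i-1}(x)$, and let a subscript $i$ denote the value at $x_i$. The chain rule gives $F'=\prod\ell_i$ and
$$\dot F=\sum_jh_j\prod_{m>j}\ell_m,\quad\frac{F''}{F'}=\sum_ib_i\prod_{m<i}\ell_m,\quad\frac{\dot F'}{F'}=\sum_ia_i+\sum_{j<i}h_jb_i\prod_{j<m<i}\ell_m.$$
Hence $I=F'\cdot J_n(\phi_g(x_1),\dots,\phi_g(x_n))$.

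The left side of \eqref{id} has degree at most $D-1$ in each variable. Our substitution turns it into a rational function $\Theta(x)$ of degree at most $(D-1)(1+D+\dots+D^{n-1})=D^n-1$. At a fixed point of $F$, the $x_i$ are regular, the $Q(x_i)$ are units, and $g(x_n)\equiv x_1$ modulo $G$. So locally
$$\Theta\equiv I\prod_i\frac{A(x_i)}{Q(x_i)^2}\equiv0\pmod G.$$
Thus $\Theta$ has $D^n+1$ zeros with multiplicity, and $\Theta=0$. Each $K(x_i)$ has degree $D$ over $K(g(x_i))$, so the monomials in the $x_i$ with all exponents less than $D$ remain linearly independent after the substitution. This proves \eqref{id}.
\end{proof}

\section{Proof in Period Two}\label{proof}

Suppose that no constant works in Theorem~\ref{main}(a). Then for each $i$ there is a moving, $2$-isospectral map $f_i\in K_i(x)$ that preserves no connection, with $d_i\ge i$, and with $p_i=0$ or $p_i\ge id_i$. Fix a nonprincipal ultrafilter on the indices and drop the index. All statements, including ``bounded'', $O(d)$ and $o(d)$, are meant along the ultrafilter. The hypothesis on the characteristic gives:
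\begin{equation}\label{small}
\text{a nonzero integer of size $O(d)$ is nonzero in $K$.}
\end{equation}

The ultraproduct $\KK$ of the fields $K$ is algebraically closed of characteristic $0$, and carries the derivation $\partial_t$. The elements of $\RR=\KK(x,y)$ are the sequences of rational functions of bounded degree. Let $\FF$ be the field of sequences in $K(x)$ of degree $O(d)$. The subfield $\KK(x)$ is algebraically closed in $\FF$. Since $d$ is unbounded, the substitution $y=f(x)$ embeds $\RR$ in $\FF$. Let $\EE$ be the algebraic closure of $\RR$ in $\overline\FF$, and write $\phi_f=(1,\ell,h,b,a,c)\in\FF^6$.

Subscripts $x,y,t$ denote the partial derivatives on $\EE$. The prime and the dot extend to $\overline\FF$, and for $q\in\EE$ we have
$$q'=q_x+\ell q_y,\qquad\dot q=q_t+hq_y.$$
An element of $\overline\FF$ is a sequence of functions of degree $O(d)$, on covers of the $x$-line of bounded degree. By \eqref{small}, its zeros and poles are $K$-rational, it has Puiseux expansions there, and its orders there are nonzero in $K$. We need two consequences.

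\begin{lem}\label{integrate}
Let $q\in\overline\FF$. If $q'=0$, then $q\in\KK$. If $q'=Az'$, where $z$ is $x$ or $y$ and $A\in\overline{\KK(z)}$, then $q\in\overline{\KK(z)}$.
\end{lem}

\begin{proof}
If $q'=0$, then $q$ has no poles by \eqref{small}. For the second statement, let $X'\to X$ be the cover of curves given by $K(x,q,A)\supseteq K(z,A)$. Its degree $N$ is $O(d)$, and $q_0=\frac1N\operatorname{Tr}q$ satisfies $\dd q_0=A\,\dd z$. The poles of $q$ lie over those of $A\,\dd z$. Over a pole of order $m+1$, at a point of ramification index $e$, the pole of $q$ has order $em$. So $q_0$ has bounded degree on $X$, and $q_0\in\overline{\KK(z)}$. Finally, $q-q_0\in\KK$ by the first statement.
\end{proof}

\begin{lem}\label{places}
Let $\nu$ be a nontrivial valuation of $\EE$ that is trivial on $\KK(x)$.
\begin{enumerate}
\item[(i)] Suppose $\nu(y)\ge0$. If $\ell\in\EE$ then $\nu(\ell)\ge0$, and if $h\in\EE$ then $\nu(h)\ge0$.
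\item[(ii)] Suppose $\ell,h\in\EE$. If $q\in\EE^*$ and $\nu(q)\ne0$, then $\nu(q')\le\nu(q)$ and $\nu(q')\le\nu(\dot q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a finite extension $\mathcal S$ of $\RR$ containing the elements in question. It is a function field in one variable over $\KK(x)$, and by Riemann--Roch it contains an element $\mu$ whose only pole is $\nu$. View the elements of $\mathcal S$ as functions on a cover $X$ of the $x$-line of bounded degree. Since $\mu$ is transcendental over $\KK(x)$, its degree on $X$ is unbounded.

Suppose first that $\mu$ has a pole $P\in X$ of unbounded order. Then $\ord_P$, taken modulo bounded integers, is a valuation of $\mathcal S$ that is trivial on $\KK(x)$ and negative on $\mu$. So it is equivalent to $\nu$.

Otherwise $\mu$ has unboundedly many poles on $X$. An element of $\mathcal S$ with $\nu\ge0$ is integral over the localization of $\KK(x)[1/\mu]$ at $1/\mu=0$. It is therefore regular at all but boundedly many of these poles. Apply this to $(v^{\nu(\mu)}\mu^{-\nu(v)})^{\pm1}$, for the finitely many nonzero elements $v$ in question. We obtain a pole $P$, with $x(P)\ne\infty$, such that $\ord_P$ is a positive multiple of $\nu$ on these elements.

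It is now enough to prove the inequalities for $\ord_P$, with a bounded error allowed in the first case. For (i), $f'$ and $\dot f$ are regular at a finite point where $f$ is regular, and at any point their pole orders exceed that of $f$ by at most $1$. For (ii), let $z=x-x(P)$ and $q=\gamma z^m+\cdots$, with $m\ne0$. Then $q'$ has order exactly $m-1$ in $z$, and $\dot q$ has order at least $m-1$. If $x(P)=\infty$, take $z=1/x$, which introduces only a bounded error.
\end{proof}

We next interpret Proposition~\ref{identity} geometrically. By a \textbf{form} we mean an exterior form over $\EE$ in four symbols $\dd x,\dd y,\dd t,\dd s$, with the usual exterior derivative. We also use these symbols as homogeneous coordinates on $\PP^3$, so that points are vector fields up to scale and planes are $1$-forms up to scale. Consider the line $L$, defined over $\FF$, with equations
$$\dd y=\ell\,\dd x+h\,\dd t,\qquad\dd s=b\,\dd x+a\,\dd t.$$
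Up to signs, its Pl\"ucker coordinates are $\phi_f$. The \textbf{slope} of a line is the ratio $\dd y/\dd x$ at its point with $\dd t=0$; the slope of $L$ is $\ell$. For $q\in\overline\FF$, put $\dd q=q'\dd x+\dot q\,\dd t$ on $L$. The equations of $L$ then read $\dd y=\dd f$ and $\dd s=\dd\log\ell$. Thus
\begin{equation}\label{restrict}
\text{restriction to $L$ commutes with $\dd$, and sends $\dd s$ to $\dd\log(\text{slope})$.}
\end{equation}
Let $Y$ be the irreducible $\EE$-subvariety of the Grassmannian whose generic point is $L$. Its function field is $\EE(\ell,h,b,a)$.

A \textbf{swap} is a $\KK$-automorphism $\sigma$ of $\EE$ that exchanges $x$ and $y$. We let it act on forms, and hence on points and lines, by also exchanging $\dd x$ and $\dd y$, fixing $\dd t$, and negating $\dd s$. It commutes with $\dd$, and it sends a line of slope $m$ to one of slope $1/\sigma(m)$. So \eqref{restrict} carries over to the generic line of $\sigma Y$.

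\begin{prop}\label{meet}
For every swap $\sigma$, every line of $Y$ meets every line of $\sigma Y$.
\end{prop}

\begin{proof}
The lines
\begin{align*}
\dd y&=\ell_1\dd x+h_1\dd t,&\dd s&=b_1\dd x+a_1\dd t,\\
\dd x&=\ell_2\dd y+h_2\dd t,&-\dd s&=b_2\dd y+a_2\dd t
\end{align*}
meet exactly when
$$(1-\ell_1\ell_2)(a_1+a_2)+b_1(h_2+\ell_2h_1)+b_2(h_1+\ell_1h_2)=0.$$
The left side is $J_2$, so $J_2$ is the relevant Pl\"ucker pairing. Let $V\subseteq\RR^6$ be the common kernel of all the linear relations over $\RR$ that $\phi_f$ satisfies. Then $Y\subseteq\PP(V\otimes\EE)$. It suffices to show that, for each polynomial vector $v\in V$, the functional $J_2(v(y,x),\cdot)$ is one of these relations.

Take $\Psi$ from Proposition~\ref{identity}, with $g=f$ and $n=2$. Putting $y=f(x)$ gives $J_2(\Phi(x),\Psi(y,x))=0$. Since $\Psi(y,x)$ has degree at most $6$ in $x$, this is a linear relation over $K(y)$ among the $42$ polynomials $x^i\Phi_m(x)$, for $0\le i\le6$ and $1\le m\le6$.

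Each of these polynomials has degree less than $5d$. So it equals $Q^4T(x,f(x))$ for a unique polynomial $T$ with $\deg_xT<d$ and $\deg_yT\le4$, because $T\mapsto Q^4T(x,f(x))$ is an injection between spaces of dimension $5d$. The relations over $K(y)$ are therefore the kernel of a matrix with $42$ columns and entries of degree at most $4$ in $y$. By Cramer's rule, this kernel has a basis of bounded degree. The basis vectors give relations over $\RR$ for $\phi_f$, so they annihilate $v$. Hence $J_2(v(x,y),\Psi(y,x))=0$ in $K[x,y]$. Exchanging $x$ and $y$, and then putting $y=f(x)$, we get $J_2(v(y,x),\phi_f)=0$.
\end{proof}

Call a vector field $W=\partial_t+w_1\partial_x+w_2\partial_y$ over $\EE$ \textbf{tangent} if $w_2=h+\ell w_1$. Call it \textbf{split} if $w_{1,y}=w_{2,x}=0$, that is, if $w_1\in\overline{\KK(x)}$ and $w_2\in\overline{\KK(y)}$. The assumption that $f$ is moving enters through the next lemma.

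\begin{lem}\label{split}
If $W$ is split and $\sigma$ is a swap, then $W$ and $\sigma^{-1}W$ are not both tangent.
\end{lem}

\begin{proof}
Otherwise $h=w_2-\ell w_1$ and $h=\sigma^{-1}w_1-\ell\,\sigma^{-1}w_2$. Let $n_1$ and $n_2$ be the degrees of $w_1$ over $\KK(x)$ and of $w_2$ over $\KK(y)$. The first equation gives $\FF(w_1)=\FF(w_2)$. This field has degree $n_1$ over $\FF$, because $\KK(x)$ is algebraically closed in $\FF$. So $n_1\le n_2$, and the second equation gives $n_2\le n_1$. Hence all four minimal polynomials remain irreducible over $\FF$. Taking normalized traces to $\FF$, we obtain rational functions $\bar w_1,\bar w_2$ over $\KK$ with
$$h=\bar w_2(y)-\ell\,\bar w_1(x)=\bar w_1(y)-\ell\,\bar w_2(x).$$
Their average satisfies \eqref{trivial}, a contradiction.
\end{proof}

We first dispose of the case in which $f$ satisfies a first-order differential equation of bounded degree.

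\begin{lem}\label{transc}
The element $\ell$ is transcendental over $\EE$.
\end{lem}

\begin{proof}
Suppose that $\ell\in\EE$. For a swap $\sigma$, put $\tilde\ell=\sigma\ell$ and $\lambda=\ell\tilde\ell$.

Assume first that $\lambda\in\KK$ for every swap. Then the conjugates of $\ell$ over $\RR$ are $\KK$-multiples of $\ell$. So some power $r=\ell^N$ lies in $\RR$, and $r(x,y)r(y,x)\in\KK$. By Lemma~\ref{places}(i), the poles of $r$ lie on horizontal and vertical lines, and hence so do its zeros. It follows that $\ell_x/\ell=\eta(x)$ and $\ell_y/\ell=-\eta(y)$ for a rational function $\eta$. This gives \eqref{conn}, a contradiction.

So fix $\sigma$ with $\lambda\notin\KK$. The general lines of $Y$ and $\sigma Y$ have equations
$$\dd y=\ell\,\dd x+H\dd t,\quad\dd s=\dd\log\ell\qquad\text{and}\qquad\dd x=\tilde\ell\,\dd y+\tilde H\dd t,\quad\dd s=-\dd\log\tilde\ell.$$
Since they meet, $W\lambda=0$ for the vector field $W$ with
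$$w_1=\frac{\tilde H+\tilde\ell H}{1-\lambda},\qquad w_2=\frac{H+\ell\tilde H}{1-\lambda}.$$
If $h\notin\EE$, then $H,\tilde H\in\EE$ are arbitrary, which forces $\lambda_x=\lambda_y=0$. So $h\in\EE$, $H=h$, and $\tilde H=\tilde h:=\sigma h$. Both $W$ and $\sigma^{-1}W$ are tangent. Moreover $\lambda'\neq0$ by Lemma~\ref{integrate}, and the equation $W\lambda=0$ reads
\begin{equation}\label{w1}
w_1=-\dot\lambda/\lambda'.
\end{equation}
We will show that $w_1\in\overline{\KK(x)}$. The same argument for $\sigma^{-1}$ gives $\sigma^{-1}w_2\in\overline{\KK(x)}$, so that $W$ is split, contrary to Lemma~\ref{split}.

Suppose then that $\nu(w_1)<0$ for a valuation $\nu$ of $\EE$ that is trivial on $\KK(x)$. By \eqref{w1} and Lemma~\ref{places}(ii),
\begin{equation}\label{unit}
\nu(\lambda-\lambda_0)=0\quad\text{for every $\lambda_0\in\KK$ with $\dot\lambda_0=0$.}
\end{equation}
In particular $\lambda$ and $1-\lambda$ are units. If $\nu$ is trivial on $\KK(y)$, apply Lemma~\ref{places}(i) to $\nu$ and to $\nu\circ\sigma$. It shows that $h,\tilde\ell,\tilde h$ are integral, and hence so is $w_1$.

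So $\nu$ is nontrivial on $\KK(y)$. Conjugating $f$ by an element of $\PGL_2(\KK)$ leaves $\lambda$ unchanged and changes $w_1$ by an affine transformation over $\KK(x)$. We may therefore assume that $\nu(y)>0$, and expand the elements of $\EE$ as Puiseux series in $y$ over $\overline{\KK(x)}$.

Lemma~\ref{places}(ii), with $q=y$, gives $\nu(\ell)\le\nu(y)$ and $\nu(\ell)\le\nu(h)$. So $\tilde\ell h=\lambda h/\ell$ is integral, and
$$\tilde h=\gamma y^{-m}+\cdots,\qquad\tilde\ell=\beta y^{-1}+\cdots,$$
where $m>0$ and $\gamma\ne0$, while $\beta$ may be zero. Applying $\sigma$ to $h'=\dot\ell$ gives $\tilde h_y+\tilde\ell\tilde h_x=\tilde\ell_t+\tilde h\tilde\ell_x$. The coefficient of $y^{-m-1}$ in this equation gives $\beta\gamma_x-\gamma\beta_x=m\gamma$. Thus $\beta\ne0$, and $q=\gamma/\beta$ satisfies $q_x/q=m/\beta$. If $\lambda_0$ is the constant term of $\lambda$, it follows that
$$\ell=\frac{\lambda_0q_x}{mq}\,y+\cdots,\qquad h=\delta y+\cdots$$
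for some $\delta\in\overline{\KK(x)}$. Consequently $\lambda'$ and $\dot\lambda$ are integral, and the constant term of $\lambda'$ is $\lambda_{0,x}$. Since $w_1$ has a pole, \eqref{w1} forces $\lambda_0\in\KK$. The coefficient of $y$ in $h'=\dot\ell$ now gives
$$\dot\lambda_0\,q_x/q=(m\delta-\lambda_0q_t/q)_x.$$
The logarithmic differential of the nonconstant algebraic function $q$ has a nonzero residue, while an exact differential has none. So $\dot\lambda_0=0$, which contradicts \eqref{unit}.
\end{proof}

Thus $Y$ and $\sigma Y$ are irreducible families of positive dimension. By Proposition~\ref{meet}, one of three things happens:
\begin{itemize}
\item all their lines pass through one point;
\item all their lines lie in one plane;
\item they are the two rulings of a smooth quadric.
\end{itemize}
Indeed, if general lines of $Y$ are skew, then $\sigma Y$ is the family of transversals to three of them, and we are in the third case. Otherwise the lines of $Y$ have a common point or a common plane. If they have a common point that the general line of $\sigma Y$ misses, then $Y$ is a plane pencil and its plane contains $\sigma Y$. The case of a common plane is dual. We exclude the three cases in turn.

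\begin{lem}\label{point}
The lines of $Y$ and $\sigma Y$ do not all pass through one point.
\end{lem}

\begin{proof}
We begin with a computation that will be used again. The line $L$ misses the point $\partial_s$. Suppose that it contains a point $W+\xi\partial_s$, where $W$ is a nonzero $\EE$-combination of $\partial_x,\partial_y,\partial_t$. Since $\ell\notin\EE$, we can normalize $W=\partial_t+w_1\partial_x+w_2\partial_y$. Then $h=w_2-\ell w_1$ and $\xi=a+bw_1$. Differentiating the first equation, and using $h'=\ell a$ and $\ell'=\ell b$, we find
\begin{equation}\label{xi}
\xi=w_{2,x}\,\ell^{-1}+(w_{2,y}-w_{1,x})-w_{1,y}\,\ell.
\end{equation}
For a common point we have $\xi\in\EE$, so $W$ is split by Lemma~\ref{transc}. Both $W$ and $\sigma^{-1}W$ are tangent, which contradicts Lemma~\ref{split}.
\end{proof}

\begin{lem}\label{quadric}
The families $Y$ and $\sigma Y$ are not the two rulings of a smooth quadric.
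\end{lem}

\begin{proof}
Suppose they rule the quadric $\QQ$, so that $\sigma\QQ=\QQ$. The slope is a nonconstant rational function on each ruling. The field $\EE(Y)$ is finite over $\EE(\ell)$ and contains $h$, $\ell'$ and $\dot\ell$, so it is stable under both derivations.

\emph{Step 1: the point $\partial_s$ is not on $\QQ$.} Otherwise, let $M$ be the line of $\sigma Y$ through it. The line $L$ meets $M$ at a point $W+\xi\partial_s$ as in \eqref{xi}, and $\xi$ generates $\EE(Y)$. So \eqref{xi} has degree one in $\ell$, and $\xi=\infty$ corresponds to $\ell=0$ or to $\ell=\infty$. The tangent plane to $\QQ$ at $W+\xi\partial_s$ is spanned by $L$ and $M$, so it is $\dd y-w_2\dd t=\ell(\dd x-w_1\dd t)$. Hence the tangent plane at $\partial_s$ is $\dd y=w_2\dd t$ or $\dd x=w_1\dd t$. Neither is fixed by $\sigma$, a contradiction.

\emph{Step 2: a normal form.} If the plane $\dd t=0$ is tangent to $\QQ$, the point of tangency is fixed by $\sigma$ and is not $\partial_s$. So its coordinates $\dd x$ and $\dd y$ are both nonzero. Their ratio is the value of the slope function at the two lines of $\QQ$ in that plane. Hence no line of $\QQ$ of slope $0$ or $\infty$ lies in $\dd t=0$.

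Choose $L_0,L_\infty\in Y$ of slopes $0$ and $\infty$. The planes joining them to $\partial_s$ are, respectively,
$$\vartheta_2=\dd y-w_2\dd t\qquad\text{and}\qquad\vartheta_1=\dd x-w_1\dd t,$$
for some $w_1,w_2\in\EE$. These planes also contain lines $\tilde L_0,\tilde L_\infty\in\sigma Y$, of slopes $0$ and $\infty$. Put $W=\partial_t+w_1\partial_x+w_2\partial_y$.

If a $1$-form vanishes on one of these four lines, then so does its differential. To see this for $L_0$, note that $\ell,h,b,a$ lie in the local ring $\mathcal O$ of $Y$ at $L_0$. So each of our two derivations $\delta$ maps $\EE$ into $\mathcal O$ and satisfies $\delta\ell/\ell\in\mathcal O$. As $\ell$ vanishes at $L_0$, this implies $\delta z/z\in\mathcal O$ for a coordinate $z$ on $Y$ vanishing at $L_0$. Thus $\delta$ preserves $\mathcal O$ and its maximal ideal, and the assertion follows from \eqref{restrict}. For $L_\infty$, argue in the same way with the derivations dual to $\dd y,\dd t$. For the other two lines, apply $\sigma^{-1}$.

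Applied to $\vartheta_1$ and $\vartheta_2$, this shows that $W$ is split. Let $\alpha_1$ be the plane spanned by $L_0$ and $\tilde L_\infty$, and $\alpha_2$ the plane spanned by $L_\infty$ and $\tilde L_0$. Neither contains $\partial_s$, so we may write $\alpha_i=\dd s-\omega_i$, with $\omega_i$ free of $\dd s$. The four lines form a skew quadrilateral. Hence $\alpha_1,\alpha_2,\vartheta_1,\vartheta_2$ are a basis, $\tau=(\omega_2-\omega_1)(W)$ is nonzero, and $\QQ$ has the equation $\alpha_1\alpha_2=\Omega\vartheta_1\vartheta_2$ for some $\Omega\in\EE^*$. The form $\dd\alpha_i$ is free of $\dd s$ and vanishes on both planes $\vartheta_1=0$ and $\vartheta_2=0$. Therefore
\begin{equation}\label{dalpha}
\dd\alpha_i=\gamma_i\,\Omega\,\vartheta_1\wedge\vartheta_2,\qquad\gamma_i\in\EE.
\end{equation}
For a parameter $\zeta$, put $\beta_1=\zeta\vartheta_1$ and $\beta_2=\Omega\zeta^{-1}\vartheta_2$. The two rulings are
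$$Y:\ \alpha_1=\beta_1,\ \alpha_2=\beta_2;\qquad\qquad\sigma Y:\ \alpha_2=-\beta_1,\ \alpha_1=-\beta_2.$$
The two lines with parameter $\zeta$ lie in the plane $\alpha_1-\alpha_2=\beta_1-\beta_2$, which contains $\partial_s$. So they have the same slope, say $\ell_1\zeta^j+\cdots$ near $\zeta=0$, with $\ell_1\in\EE^*$ and $j\ge1$.

\emph{Step 3: $\gamma_1+\gamma_2=-1/j$.} Regard $\zeta$ as the generator of $\EE(Y)\subset\overline\FF$. Differentiating $\alpha_1=\beta_1$ on $L$ gives
$$(\dd\log\zeta+w_{1,x}\dd t)\wedge\beta_1=\gamma_1\,\beta_1\wedge\beta_2.$$
Let $\delta$ be the derivation $q\mapsto\dot q+w_1q'$, so that $\beta_1(\delta)=0$. Contracting with $\delta$, and using \eqref{restrict}, we get
$$\delta\log\zeta+w_{1,x}=\gamma_1\cdot(\omega_2-\omega_1)(\delta),\qquad\delta\log\ell=\omega_1(\delta).$$
At $\zeta=0$, the derivation $\delta$ acts on $\EE$ as $W$. Evaluating there gives
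$$\omega_1(W)=W\log\ell_1+j(\gamma_1\tau-w_{1,x}).$$
The same computation on $\sigma Y$ exchanges $\alpha_1$ and $\alpha_2$, and gives
$$\omega_2(W)=W\log\ell_1+j(-\gamma_2\tau-w_{1,x}).$$
Subtracting, $\tau=-j(\gamma_1+\gamma_2)\tau$, as required.

\emph{Step 4: integration.} By Step 3 and \eqref{dalpha}, the form $\Omega\,\vartheta_1\wedge\vartheta_2$ is closed, and so are its multiples by $\gamma_1$ and $\gamma_2$. This means that
$$W\log\Omega+w_{1,x}+w_{2,y}=0,\qquad W\gamma_1=W\gamma_2=0.$$
Put $m=\Omega_x/\Omega$ and $\kappa=\dd\log\zeta+w_{1,x}\dd t-m\vartheta_1$. The first equation and its $x$-derivative give
$$\dd\beta_1=\kappa\wedge\beta_1,\qquad\dd\beta_2=-\kappa\wedge\beta_2,\qquad\dd\kappa=m_y\,\vartheta_1\wedge\vartheta_2.$$
On $L$, the forms $\beta_1,\beta_2$ are a basis and $\dd\beta_i=\gamma_i\beta_1\wedge\beta_2$. Hence
\begin{equation}\label{kappa}
\kappa=-\gamma_2\beta_1-\gamma_1\beta_2\quad\text{on }L.
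\end{equation}
Differentiating \eqref{kappa} gives $m_y=\gamma_{2,y}\zeta-\gamma_{1,x}\Omega\zeta^{-1}-2\gamma_1\gamma_2\Omega$. Since $\zeta$ is transcendental over $\EE$, we get $\gamma_{2,y}=\gamma_{1,x}=0$, and so $\gamma_1,\gamma_2\in\KK$ by Step 3. We also get the first of the equations
$$m_y=-2\gamma_1\gamma_2\Omega,\qquad\zeta'=m\zeta-\gamma_2\zeta^2-\gamma_1\Omega\ell,$$
and the second is the coefficient of $\dd x$ in \eqref{kappa}.

If $\gamma_1\gamma_2=0$, then $m_y=0$, so $\Omega=AB$ with $A\in\overline{\KK(x)}$ and $B\in\overline{\KK(y)}$. When $\gamma_1=0$ we have $(A/\zeta)'=\gamma_2A$, and when $\gamma_2=0$ we have $(\zeta/A)'=-\gamma_1By'$. In both cases Lemma~\ref{integrate} gives $\zeta\in\EE$, a contradiction.

If $\gamma_1\gamma_2\ne0$, put $\psi_0=-m/2$ and $S=\psi_{0,x}+\psi_0^2$. Then $\psi_{0,y}=\gamma_1\gamma_2\Omega\ne0$ and $S_y=0$. Specializing $y$ to general elements of $\KK$ in $\psi_0$, we obtain three distinct solutions in $\overline{\KK(x)}$ of the Riccati equation $\psi'+\psi^2=S$. By the last display, $\psi=\psi_0+\gamma_2\zeta$ is also a solution. The cross-ratio of four solutions has derivative zero, so it lies in $\KK$ by Lemma~\ref{integrate}. Again $\zeta\in\EE$, a contradiction.
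\end{proof}

We are left with the case in which, for every swap $\sigma$, the lines of $Y$ and $\sigma Y$ lie in one plane. This plane is determined by $Y$. Since $\ell\notin\EE$, it has the form $\dd s=\omega$, with $\omega$ free of $\dd s$. We have $\sigma\omega=-\omega$ for every swap, so $\omega$ is defined over $\RR$. By \eqref{restrict}, $\dd\omega$ vanishes on all lines of both families. If $\dd\omega\ne0$, its kernel in the span of $\partial_x,\partial_y,\partial_t$ is generated by one vector $W$, and all these lines contain $W+\omega(W)\partial_s$. This contradicts Lemma~\ref{point}, so $\dd\omega=0$. Dropping the $\dd t$ term of $\omega$, we see that the next lemma completes the proof of Theorem~\ref{main}(a).

\begin{lem}
There is no closed rational $1$-form $\omega=A\,\dd x+B\,\dd y$ on the $(x,y)$-plane over $\KK$ that changes sign when $x$ and $y$ are exchanged and satisfies $b=A+B\ell$.
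\end{lem}

\begin{proof}
Like every closed rational form on the plane, $\omega$ can be written as $\dd q+\sum r_j\,\dd\log\rho_j$. Here $q\in\RR$ and $r_j\in\KK^*$, and the polynomials $\rho_j$ define distinct irreducible curves $Z_j\subset\PP^1\times\PP^1$. On the graph $\Gamma$ of $f$, we have $\omega=\dd\log f'$. So $\dd q$ has at most simple poles on $\Gamma$, and $q$ is constant by \eqref{small}. Comparing residues,
\begin{equation}\label{res}
\sum_jr_j\ord_P\rho_j=\ord_Pf'\quad\text{in $K$, for all }P\in\Gamma.
\end{equation}
Exchanging $x$ and $y$ permutes the $Z_j$ and negates the $r_j$. If all the $Z_j$ are horizontal or vertical lines, then $\omega=\eta(x)\dd x-\eta(y)\dd y$, and \eqref{conn} holds. So some $Z_j$ is not such a line; call these curves \textbf{oblique}.

For a non-vertical $Z_j$, put $n_j=\deg_y\rho_j$. Call $Z_j$ \textbf{thin} if it meets $\Gamma$ in $o(d)$ distinct points, and \textbf{special} if it meets $\Gamma$ in boundedly many. We claim that two distinct thin curves $Z_i,Z_j$ are not both special, and that they satisfy
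\begin{equation}\label{thin}
n_i(1-r_i)+n_j(1-r_j)=0.
\end{equation}
The function $v=\rho_i^{n_j}/\rho_j^{n_i}$ has $o(d)$ distinct zeros and poles on $\Gamma$. So $\psi=v'/v$ has degree $o(d)$, and has bounded degree if both curves are special. But $\psi=v_x/v+\beta\ell$, where $\beta=v_y/v\ne0$, so $\psi$ is transcendental over $\RR$ by Lemma~\ref{transc}. This proves the first assertion.

Next, $\ell'=\ell(A+B\ell)$ shows that $\psi'$ is a polynomial of degree at most two in $\psi$ over $\RR$. The coefficient of $\psi^2$ is $\kappa=(\beta_y+\beta B)/\beta^2$. The functions of degree $o(d)$ form a field that contains $\KK(x)$, $\psi$ and $\psi'$, and $y$ is transcendental over it. Differentiating our expression for $\psi'$ with respect to $y$ over this field, and using the transcendence of $\psi$, we get $\kappa_y=0$. The residues of $B=-\beta_y/\beta+\kappa\beta$ along $Z_i$ and $Z_j$ are therefore $r_i=1+\kappa n_j$ and $r_j=1-\kappa n_i$. This proves \eqref{thin}.

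Now let $Z_j$ be neither vertical nor special. At all but boundedly many points of $Z_j\cap\Gamma$, equation \eqref{res} reads $r_jm=e-1$, where $m$ is the intersection multiplicity and $e$ is the local degree of $f$. By \eqref{small}, $e>1$.
\begin{itemize}
\item If $Z_j$ is horizontal, then $m=e$ and $r_j=1-1/e$. So $e$ is the same at all these points, and $Z_j$ is thin if $e$ is unbounded.
\item If $Z_j$ is oblique, it is smooth with non-horizontal tangent outside a bounded set, so $m=1$. Thus $r_j=e-1$ is an integer between $1$ and $d$. By the Riemann--Hurwitz formula, $Z_j$ is thin if this integer is unbounded.
\end{itemize}

An oblique curve and its mirror image have opposite coefficients. So they are distinct, and by \eqref{small} one of them is special. At most one curve is special, so there are exactly two oblique curves. They are a special curve $Z_1$ and its mirror image $Z_2$, with $r_1=-r$ and $r_2=r$ for an integer $1\le r<d$.

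If $r$ were unbounded, \eqref{thin} and \eqref{small} would give $r(n_2-n_1)=n_1+n_2$ in $\mathbb{Z}$, which is absurd. So $r$ is bounded. If $e$ were unbounded for a horizontal $Z_j$, then \eqref{thin} would give $en_1(1+r)+1=0$ in $K$, contrary to \eqref{small}. The vertical lines are mirror images of the horizontal ones. Hence every $r_j$ is a rational number with bounded numerator and denominator.

Finally, $Z_1\cdot\Gamma\ge d$ and $Z_1$ is special, so their intersection multiplicity is unbounded at some point $P$. Since $\Gamma$ is smooth, every other irreducible curve $Z$ satisfies
$$\min\{(Z_1\cdot\Gamma)_P,\ (Z\cdot\Gamma)_P\}\le(Z_1\cdot Z)_P.$$
So at $P$, the graph has bounded contact with the other $Z_j$, with the lines at infinity, and with the horizontal line through $P$. In \eqref{res}, then, $\ord_P\rho_1$ is unbounded and of size $O(d)$, while all the other orders are bounded. Clearing denominators, we contradict \eqref{small}.
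\end{proof}

\section{Proof in Arbitrary Degree}\label{arbitrary}

For a longer cycle, the identity \eqref{id} can be solved by linear algebra alone, so no limit is needed.

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Let $g=f^j$, and take $\Psi$ from Proposition~\ref{identity} with $n=8$. Define a bilinear product $v_1*v_2$ of vectors by
\begin{gather*}
u=u_1u_2,\qquad\ell=\ell_1\ell_2,\qquad h=h_1\ell_2+u_1h_2,\qquad b=b_1u_2+\ell_1b_2,\\
a=a_1u_2+u_1a_2+h_1b_2,\qquad c=c_1\ell_2+\ell_1c_2-b_1h_2.
\end{gather*}
From the definitions,
$$\phi_{g^2}(x)=\phi_g(x)*\phi_g(g(x)),\qquad J_n(v_1*v_2,v_3,\dots)=J_{n+1}(v_1,v_2,v_3,\dots).$$
Let $V$ be the $K(x,y)$-span of the vectors $\Psi(x,z)*\Psi(z,y)$, for $z\in K$. Since $J_n$ is cyclically invariant, \eqref{id} gives
\begin{equation}\label{four}
J_4\bigl(v_1(x_1,x_2),v_2(x_2,x_3),v_3(x_3,x_4),v_4(x_4,x_1)\bigr)=0\quad\text{for all }v_i\in V.
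\end{equation}

Suppose first that the projection of $V$ to the coordinates $(u,\ell)$ has rank one. Let $r$ be the ratio $\ell/u$ for $\Psi$. Then $r(x,z)r(z,y)$ does not depend on $z$. Its logarithmic derivative in $z$ shows that $r_x/r=\eta(x)$ and $r_y/r=-\eta(y)$ for a rational function $\eta$. Since $g'=r(x,g(x))$, the map $g$ preserves a connection, and so does $g^2$.

Otherwise the projection has rank two. Take any $v_1,v_2\in V$ with $(u,\ell)=(0,1)$, and any $v_3,v_4\in V$ with $(u,\ell)=(1,0)$. Vectors of these two kinds span $V$, and \eqref{four} becomes
$$\bigl(h_4(x_4,x_1)+h_1(x_1,x_2)\bigr)\bigl(b_2(x_2,x_3)+b_3(x_3,x_4)\bigr)=0.$$
The two factors involve disjoint choices, so one of them vanishes for all choices. If it is the first, then $h_4(x_4,x_1)=-h_1(x_1,x_2)$ is a fixed function $w(x_1)$, and so $h=w(y)u-w(x)\ell$ on $V$. If it is the second, then in the same way $b=\eta(x)u-\eta(y)\ell$ on $V$. The relation obtained holds for $\Psi(x,z)*\Psi(z,y)$ identically in $z$. Putting $z=g(x)$ and $y=g^2(x)$, we find that $g^2$ satisfies \eqref{trivial} or \eqref{conn}.

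It remains to pass from $g^2=f^{2j}$ to $f$. The solutions of \eqref{trivial} and \eqref{conn} are the fixed points of the affine operators
$$w\mapsto(w\circ f-\dot f)/f',\qquad\eta\mapsto f''/f'+f'\cdot(\eta\circ f).$$
The operators attached to $f^{2j}$ are the $2j$th iterates of these. Since $j\le4$ and $d^j\ge74$, we have $d\ge3$. So $p=0$ or $p\ge5$, and $2j$ is invertible in $k$. Averaging over a periodic orbit of the operator, we obtain a solution of \eqref{trivial} or \eqref{conn} for $f$. As $f$ is moving, it preserves a connection.
\end{proof}

\end{document}
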